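\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\ee}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\Sineb}{\textup{Sine}_\beta}
\newcommand{\Bess}{\textup{Bess}_{a,\beta}}

\begin{document}

\title{The smallest gaps of $\beta$-ensembles:\\ Poisson limits for every $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit law of the smallest gaps of $\beta$-ensembles for every $\beta>0$. For the circular ensemble the rescaled gaps are close to a Poisson process in total variation, with a power rate. This extends a theorem of Feng and Wei from integer $\beta$ to all $\beta$, as they conjectured. On the line we prove a Poisson limit for every confining $C^2$ potential, with no assumption on the equilibrium measure. We also treat clusters of more than two points, and the hard edge. The independence behind these limits comes from an oscillatory sum of Pr\"ufer phases.
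\end{abstract}

\section{Introduction}

The eigenvalues of the classical random matrices repel each other. A gap is smaller than $s$ mean spacings with probability of order $s^{\beta+1}$, where $\beta=1,2,4$ according to the symmetry class. If the gaps were independent, the smallest ones among $n$ would measure about $n^{-1/(\beta+1)}$ mean spacings and would form a Poisson process. We show that this prediction is correct for $\beta$-ensembles with arbitrary $\beta>0$.

Write $\Delta(x)=\prod_{i<j}(x_j-x_i)$. The circular ensemble, the ensemble with potential $V$, and the Laguerre ensemble with parameter $a>-1$ each have $n$ points. Their densities are proportional to
\begin{align}
&|\Delta(e^{i\theta_1},\dots,e^{i\theta_n})|^\beta, &&\theta_i\in[0,2\pi),\label{circ}\\
&|\Delta(\lambda)|^\beta\prod_i e^{-\frac{\beta n}{2}V(\lambda_i)}, &&\lambda_i\in\rr,\label{pot}\\
&|\Delta(\lambda)|^\beta\prod_i\lambda_i^{\frac\beta2(a+1)-1}e^{-\frac\beta2\lambda_i}, &&\lambda_i>0.\label{lag}
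\end{align}
For quadratic $V$ the local limit of \eqref{pot} in the bulk is the stationary process $\Sineb$ of Valk\'o and Vir\'ag \cite{VV}, normalized to have intensity $1/2\pi$. The points $n\theta_i$ of \eqref{circ}, extended periodically, converge to the same process \cite{KS,Nak}. In \eqref{lag} the lowest points $n\lambda_1<n\lambda_2<\cdots$ converge jointly to the hard edge process $\Lambda_1<\Lambda_2<\cdots$, which is simple and tends to infinity \cite{RR}. Following \cite{Hol}, we write $\Bess=\{\sqrt{\Lambda_i}\}$.

For $\beta=2$ the smallest gaps were studied with determinantal formulas by Vinson \cite{Vin}, Soshnikov \cite{Sos}, and Ben Arous and Bourgade \cite{BB}. Feng and Wei \cite{FW} proved the Poisson limit for \eqref{circ} when $\beta$ is a positive integer, using inequalities for Selberg-type integrals, and conjectured it for all $\beta>0$. The Gaussian ensembles with $\beta=1$ and $\beta=4$ were treated in \cite{FTW} and \cite{FLY}. Gaussian results have been transferred to a class of matrix models with $\beta=2$ \cite{FG} and to Wigner matrices with smooth entries \cite{Bou}. The question of extreme gaps for arbitrary $\beta$ and potential is raised in \cite{LLM}. We know of no earlier limit law for the smallest gap at a non-integer $\beta$.

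We start from an idea in Holcomb's proof of the transition from $\Bess$ to $\Sineb$ \cite[Proposition 6]{Hol}. Far from the edge the phase that counts the points rotates quickly. An integration by parts then shows that terms containing this phase average out, and a single source of noise acts like two independent ones. We apply this to the phases at two distant locations on the circle, and deduce that the numbers of points near these locations are almost independent. This gives a law of large numbers for short intervals that contain two points. Given everything else, the two points in such an interval have a nearly explicit law, and Stein's method turns these two facts into a Poisson approximation. In particular, we never need to decouple events whose probability is as small as $1/n$.

\subsection{Results}

We consider clusters of $m\ge2$ consecutive points, so gaps are the case $m=2$. Put $\gamma_j=\Gamma(1+j\beta/2)$ and
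\[
d_m=(m-1)\Big(1+\frac{\beta m}2\Big),\qquad
\kappa_m=\Big(\frac{\gamma_1}{2\pi}\Big)^m\Big(\frac\beta2\Big)^{\beta m(m-1)/2}\prod_{j=0}^{m-1}\frac{\gamma_j}{\gamma_{m+j}},
\]
\[
c_m=\kappa_m\int_{0<x_2<\dots<x_m<1}|\Delta(0,x_2,\dots,x_m)|^\beta\,dx_2\cdots dx_m .
\]
Thus $d_2=\beta+1$ and
\[
c_2=\frac{(\beta/2)^\beta\,\Gamma(1+\beta/2)^3}{4\pi^2\,\Gamma(2+\beta)\,\Gamma(1+3\beta/2)}.
\]
For a configuration $X=\{\dots<x_i<x_{i+1}<\cdots\}$ and a length $L$, the locations and sizes of the clusters are recorded by
\[
\Xi_m(X,L)=\sum_i\delta_{(x_i/L,\ L(x_{i+m-1}-x_i)^{d_m})}.
\]
The first result concerns the circle.

\begin{theorem}\label{thm:circ}
Fix $\beta>0$, $M\ge2$ and $Y>0$. Let $X=\{n\theta_i\}+2\pi n\zz$ with $\theta$ distributed as in \eqref{circ}, and let $1\le L\le2\pi n$. The joint law of the point processes
\[
\big\{L(x_{i+m-1}-x_i)^{d_m}:0\le x_i<L\big\}\cap[0,Y],\qquad 2\le m\le M,
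\]
is within total variation distance $CL^{-c}$ of the law of independent Poisson processes on $[0,Y]$ with rates $c_m$. Here $C,c>0$ depend only on $\beta,M,Y$. The same holds for $X=\Sineb$ and all $L\ge1$.
\end{theorem}

The choice $L=2\pi n$ covers the whole circle. In particular the smallest angular gap exceeds $sn^{-(\beta+2)/(\beta+1)}$ with probability tending to $\exp(-2\pi c_2s^{\beta+1})$. We make no attempt to optimize the exponent $c$.

Next let $V\in C^2(\rr)$ satisfy $\liminf_{|t|\to\infty}V(t)/\log|t|>2$. The empirical measure of \eqref{pot} then converges weakly, in probability, to the compactly supported equilibrium measure $\mu$. Moreover, with probability tending to one all points lie in a fixed compact interval. For these facts see \cite[Chapter 11]{PS}. We recall in Section 3 why $\mu$ has a continuous density $\rho$.

\begin{theorem}\label{thm:pot}
Fix $\beta>0$ and $V$ as above, and let $X=\{n\lambda_i\}$. As $n\to\infty$ the processes $\Xi_m(X,n)$, $m\ge2$, converge jointly in distribution on $[-\infty,\infty]\times[0,\infty)$ to independent Poisson processes with intensities
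\begin{equation}\label{intensity}
c_m\,(2\pi\rho(t))^{d_m+1}\,dt\,dy .
\end{equation}
In particular, for the ordered points and every $s>0$,
\[
\pp\Big(n^{\frac{\beta+2}{\beta+1}}\min_i(\lambda_{i+1}-\lambda_i)>s\Big)\to
\exp\Big(-c_2s^{\beta+1}\int(2\pi\rho(t))^{\beta+2}dt\Big).
\]
\end{theorem}

The support of $\mu$ may have any number of components, and $\rho$ may vanish in any manner. For $\beta=2$ and $V(t)=t^2/2$, the intensity in the variable $s=n^{4/3}(\lambda_{i+1}-\lambda_i)$ is $(48\pi^2)^{-1}(4-t^2)^2s^2\,dt\,ds$, in agreement with \cite{BB}.

At a hard edge the answer depends on whether one looks at the eigenvalues or at their square roots.

\begin{theorem}\label{thm:hard}
Fix $\beta>0$ and $a>-1$, and let $\lambda_1<\dots<\lambda_n$ be distributed as in \eqref{lag}.
\begin{enumerate}
\item[(i)] For $X=\{\sqrt{n\lambda_i}\}$ the processes $\Xi_m(X,n)$ converge as in Theorem \ref{thm:pot}, with $\rho(t)=\pi^{-1}\sqrt{4-t^2}$ on $[0,2]$.
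\item[(ii)] As $L\to\infty$ the processes $\Xi_m(\Bess,L)$ converge jointly to independent Poisson processes on $[0,\infty)^2$ with intensities $4^{d_m+1}c_m\,dt\,dy$.
\item[(iii)] We have $n\min_i(\lambda_{i+1}-\lambda_i)\Rightarrow\min_i(\Lambda_{i+1}-\Lambda_i)$, and the last minimum is almost surely attained.
\end{enumerate}
\end{theorem}

Some ingredients have known counterparts for $\Sineb$. Polynomial decay of its correlations is due to Dumaz and Malvy \cite{DM}, and its tail triviality to Assiotis and Suzuki \cite{AS}. The behavior of its correlation functions at merging points, which $\kappa_m$ describes, was found by Assiotis and Najnudel \cite{AN}. We need estimates that are uniform in $n$, and we prove them directly.

Section 2 contains the oscillation argument. Section 3 bounds the force that distant points exert on a given one, and Section 4 proves a general Poisson approximation. Theorem \ref{thm:circ} is proved in Section 5, and Theorems \ref{thm:pot} and \ref{thm:hard} in Section 6. Throughout, $N(J)$ is the number of points in $J$, $\|\cdot\|_p$ is the $L^p(\pp)$ norm, and the positive constants $C,c$ may change from line to line.

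\section{The counting function of the circular ensemble}

We use the description of \eqref{circ} by Pr\"ufer phases. Let $\alpha_0,\dots,\alpha_{n-2}$ be independent rotation invariant variables in the unit disc, with $|\alpha_k|^2$ distributed as $\mathrm{Beta}(1,\beta(n-k-1)/2)$. Let $\Theta$ be uniform on $[0,2\pi)$ and independent of them. Define
\begin{equation}\label{prufer}
\psi_0(\theta)=\theta,\quad \psi_{k+1}(\theta)=\psi_k(\theta)+\theta+\Upsilon_k(\psi_k(\theta)),\quad
\Upsilon_k(\psi)=-2\im\log(1-\alpha_ke^{i\psi}).
\end{equation}

\begin{theorem}[\cite{KN,KS}]
The set $\{\theta\in\rr:\psi_{n-1}(\theta)\in\Theta+2\pi\zz\}$ is distributed as the periodic extension of \eqref{circ}.
\end{theorem}

The map $\psi\mapsto\psi+\Upsilon_k(\psi)$ lifts a M\"obius map of the circle. It is increasing, it commutes with translation by $2\pi$, and its derivative is $(1-|\alpha_k|^2)/|1-\alpha_ke^{i\psi}|^2$. By rotation invariance, $\Upsilon_k(\psi)$ and its derivatives have mean zero given $|\alpha_k|$. We write
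\[
\sigma_k=\ee|\alpha_k|^2=\frac2{\beta(n-k-1)+2}.
\]

\begin{proposition}\label{prop:osc}
Let $X$ be the circular ensemble scaled as in Theorem \ref{thm:circ}. Let $J,J'$ be intervals of length at most $1$ whose distance in $\rr/2\pi n\zz$ is $r$. For all $F,G:\zz\to[0,1]$,
\[
\big|\cov\big(F(N(J)),G(N(J'))\big)\big|\le C(1+r)^{-c},
\]
where $C,c$ depend only on $\beta$. The same bound holds for $\Sineb$, with distance measured in $\rr$.
\end{proposition}

\begin{proof}
The last claim follows by letting $n\to\infty$. We may assume that $r$ is large, and then so is $n\ge r/\pi$. Let $\delta=r^{-\gamma}$, where $\gamma\in(0,1/2)$ will be chosen small, and let $K=\lfloor n(1-\delta)\rfloor$. Denote the endpoints of $J$ by $n\theta_1<n\theta_2$ and those of $J'$ by $n\theta_1'<n\theta_2'$. Put $D_k=\psi_k(\theta_2)-\psi_k(\theta_1)$. The following lemma, proved below, says that the count is essentially decided at step $K$.

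\begin{lemma}\label{lem:freeze}
We have $\ee|D_K-2\pi N(J)|\le C\delta^c$.
\end{lemma}

Remove the deterministic rotation by setting $\xi_{k,j}=\psi_k(\theta_j)-(k+1)\theta_j$ for $j=1,2$, and define $\xi'_k$ in the same way. Each of $\xi,\xi'$ is a Markov chain in $\rr^2$ and a martingale, in the filtration $\mathcal F_k=\sigma(\alpha_0,\dots,\alpha_{k-1})$. Interpolate $F$ and $G$ by smooth functions with bounded derivatives. By Lemma \ref{lem:freeze}, it is enough to prove that
\begin{equation}\label{smoothcov}
|\cov(f(\xi_K),g(\xi'_K))|\le C\delta^{-C}\big(r^{-1}+n^{-1/2}\big)
\end{equation}
whenever $\|f\|_{C^3},\|g\|_{C^3}\le1$, with $C$ independent of $\gamma$. Here the $C^j$ norm is the largest supremum norm of a partial derivative of order at most $j$. Indeed, the covariance in the proposition is then at most $C\delta^c+C\delta^{-C}r^{-1/2}$, and we take $\gamma$ small.

For $k\le K$ we have $\sigma_k\le C/(n\delta)$, and $\sum_{k<K}\sigma_k\le C\log(1/\delta)$. Also $\|\Upsilon_k\|_{C^3}\le C|\alpha_k|(1-|\alpha_k|)^{-3}$. Since $n\delta$ is large, the $p$th moment of this bound is $O(\sigma_k^{p/2})$ for $p\le4$.

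Let $f_k(x)$ be the expectation of $f(\xi_K)$ for the chain started from $x$ at time $k$, and define $g_k$ likewise. We claim that
\begin{equation}\label{onestep}
\|f_k\|_{C^3}\le(1+C\sigma_k)\|f_{k+1}\|_{C^3},\qquad
\|f_k-f_{k+1}\|_{C^1}\le C\sigma_k\|f_{k+1}\|_{C^3}.
\end{equation}
To see this, write $f_k(x)=\ee f_{k+1}(x+\upsilon)$ with $\upsilon_j=\Upsilon_k(x_j+(k+1)\theta_j)$, and differentiate up to three times. The highest derivative of $f_{k+1}$ is multiplied by a product of factors $1+\upsilon_j'$. This product is positive and has mean $1+O(\sigma_k)$. Each other term is a derivative of $f_{k+1}$ of order at most two, multiplied by a product $R$ that contains $\upsilon_j''$ or $\upsilon_j'''$. Since $\ee R$ and $\ee(|R||\upsilon|)$ are $O(\sigma_k)$, such a term has mean $O(\sigma_k)\|f_{k+1}\|_{C^3}$. This proves the first bound. The second follows from Taylor's formula and $\ee\upsilon_j=\ee\upsilon_j'=0$. In particular all $f_k,g_k$ have $C^3$ norm at most $\delta^{-C}$.

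Since $f_k(\xi_k)$ and $g_k(\xi'_k)$ are martingales, the covariance in \eqref{smoothcov} equals
\[
\sum_{k<K}\ee\cov\big(f_{k+1}(\xi_{k+1}),g_{k+1}(\xi'_{k+1})\mid\mathcal F_k\big).
\]
We expand to first order in $\alpha_k$. The linear part of $\Upsilon_k(\psi)$ is $2\im(\alpha_ke^{i\psi})$, and the covariance of its values at $\psi$ and $\psi'$ is $2\sigma_k\cos(\psi-\psi')$. The remainder in the $k$th term is $O(\delta^{-C}\sigma_k^{3/2})$. So the covariance is
\begin{equation}\label{oscsum}
2\re\sum_{j,l=1}^2\sum_{k<K}e^{i(k+1)(\theta_j-\theta_l')}\sigma_kh_k^{jl}+O(\delta^{-C}n^{-1/2}),
\end{equation}
where
\[
h_k^{jl}=\ee H_k(\xi_k,\xi_k'),\qquad H_k(x,x')=\partial_jf_{k+1}(x)\,\partial_lg_{k+1}(x')\,e^{i(x_j-x_l')}.
\]
The exponential in \eqref{oscsum} oscillates, while its coefficient changes slowly. Indeed $\|H_k\|_{C^2}\le C\delta^{-C}$, and $\sup|H_{k+1}-H_k|\le C\delta^{-C}/n$ by \eqref{onestep}. The increments of $(\xi,\xi')$ have conditional mean zero and conditional variance $O(\sigma_k)$. Hence $|h^{jl}_{k+1}-h^{jl}_k|\le C\delta^{-C}/n$. As $\sigma_k$ is monotone, both the supremum and the total variation of $(\sigma_kh_k^{jl})_{k<K}$ are at most $C\delta^{-C}/n$. The partial sums of $e^{ik(\theta_j-\theta_l')}$ are bounded by $Cn/r$. Summation by parts gives \eqref{smoothcov}.
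\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:freeze}]
Let $K_0=\lfloor n(1-\sqrt\delta)\rfloor$. For $k\ge K_0$ let $\tilde\psi_k$ follow the recursion \eqref{prufer} with $\theta=\theta_1$, started from $\tilde\psi_{K_0}=\psi_{K_0}(\theta_2)$. Put $\tilde D_k=\tilde\psi_k-\psi_k(\theta_1)$, and let $\tilde N$ be the number of points of $\Theta+2\pi\zz$ in $(\psi_{n-1}(\theta_1),\tilde\psi_{n-1}]$.

By monotonicity $\tilde D_k\le D_k$ and $\tilde N\le N(J)$. Computing means, we find that $\ee|D_K-\tilde D_K|$ and $2\pi\ee|N(J)-\tilde N|$ are at most $(n-K_0)/n\le C\sqrt\delta$.

The sequence $\tilde D_{K_0},\dots,\tilde D_{n-1},2\pi\tilde N$ is a martingale that stays between two consecutive multiples of $2\pi$ and ends at one of them. If $p$ is the fractional part of $\tilde D_K/2\pi$, it follows that
\[
\ee\big[|2\pi\tilde N-\tilde D_K|\mid\mathcal F_K\big]=4\pi p(1-p)\le C|\sin(\tilde D_K/2)|^{1/2}.
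\]
A M\"obius map multiplies the length of a chord by the geometric mean of its derivatives at the two endpoints. By Cauchy--Schwarz, step $k$ therefore multiplies $\ee|\sin(\tilde D_k/2)|^{1/2}$ by at most $\ee(1+\Upsilon_k'(0))^{1/2}$.

Write $(1-z)^{-1/2}=\sum b_jz^j$, so that $0<b_j\le1/2$ for $j\ge1$. Given $|\alpha_k|^2=t$, Parseval's identity shows that the mean of $(1+\Upsilon_k'(0))^{1/2}$ is
\[
\sqrt{1-t}\sum_jb_j^2t^j\le\frac{1+\sqrt{1-t}}2\le1-\frac t4 .
\]
Thus $\ee|\sin(\tilde D_K/2)|^{1/2}\le\prod_{K_0\le k<K}(1-\sigma_k/4)\le C\delta^c$.
\end{proof}

\section{The force on a point}

Let $X$ be a random configuration with a fixed finite number of points, on an interval or on the circle $\rr/2\pi n\zz$. Suppose that, given the points outside $[k-3,k+3]$, the $N$ points inside, listed in random order, have density proportional to $|\Delta(x)|^\beta e^{g(x)}$. Put
\begin{equation}\label{defA}
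A=1+N+\sup\{|\partial_lg(x)|:l\le N,\ |x_l-k|\le2\}.
\end{equation}
This variable depends only on the points outside. We call a family of pairs $(X,k)$ \emph{tame} if each moment of $A$ is bounded uniformly over the family.

\begin{proposition}\label{prop:tame}
The following families are tame.
\begin{enumerate}
\item[(a)] The configurations $\{n\lambda_i\}$ from \eqref{pot}, with $n$ large and $k/n$ in a fixed compact interval.
\item[(b)] The configurations $\{n\theta_i\}$ from \eqref{circ}, with $n\ge3$ and $k$ arbitrary.
\item[(c)] The configurations $\{\sqrt{n\lambda_i}\}$ from \eqref{lag}, with $10\le k\le4n$.
\end{enumerate}
\end{proposition}

The proof tests the loop equation against powers of the Stieltjes transform, a method we take from Bourgade, Mody and Pain \cite{BMP}. Consider a \emph{log-gas}, that is, a density proportional to $|\Delta(x)|^\beta\prod_ie^{-U(x_i)}$ on an interval. Put
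\[
S=S(z)=\sum_i\frac1{x_i-z},\qquad
\mathcal L=\beta\sum_{i<j}\frac{\varphi(x_i)-\varphi(x_j)}{x_i-x_j}+\sum_i(\varphi'-U'\varphi)(x_i).
\]
For the functions $\varphi$ used below, integration by parts produces no boundary terms. It gives
\begin{equation}\label{ibp}
\ee\Big[\mathcal LF+\sum_i\varphi(x_i)\partial_iF\Big]=0
\end{equation}
for every polynomial $F$ in $S$ and $\bar S$.

\begin{lemma}\label{lem:loop}
Let $\eta=\im z\ge1$ and $P(s)=(s+b)^2+q$ with $b,q$ real. Suppose that $|\varphi|\le C_0/\eta$ and
\[
\big|\mathcal L+\tfrac\beta2P(S)\big|\le(1+|S|)(C_0/\eta+\mathcal E),
\]
where $\mathcal E\ge0$ is random and $|b|,|q|,\mathcal E\le C_0$. Then for each integer $p\ge1$,
\[
\|S\|_p\le C,\qquad\|P(S)\|_{2p}\le C(\eta^{-1}+\|\mathcal E\|_{4p}),
\]
with $C$ depending only on $\beta,p,C_0$.
\end{lemma}

\begin{proof}
Note that $|S|\le n$ and $\sum_i|\varphi(x_i)\partial_iS|\le C_0\eta^{-2}\im S$. Taking $F=\bar S^2|S|^{2p}$ in \eqref{ibp} gives $\ee|S|^{2p+4}\le C\ee(1+|S|)^{2p+3}$, which proves the first bound. Now take $F=\overline{P(S)}\,|P(S)|^{2p-2}$ and put $u=\|P(S)\|_{2p}$. H\"older's inequality and the first bound give
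\[
u^{2p}\le Cu^{2p-1}(\eta^{-1}+\|\mathcal E\|_{4p})+Cu^{2p-2}\eta^{-2},
\]
and the second bound follows.
\end{proof}

We apply the lemma in two settings. In both we use that the divided difference of $1/(x-z)$ is $-1/((x-z)(y-z))$, and that $\sum_i|x_i-z|^{-2}=\eta^{-1}\im S$.

\subsubsection*{A general potential}

Define the continuous functions
\begin{equation}\label{bq}
b(t)=\frac{V'(t)}2,\qquad q(t)=\int\frac{V'(x)-V'(t)}{x-t}\,d\mu(x)-b(t)^2 .
\end{equation}
Since $\mu$ minimizes $\int V\,d\mu-\iint\log|x-y|\,d\mu\,d\mu$, we have $\iint\frac{\varphi(x)-\varphi(y)}{x-y}\,d\mu\,d\mu=\int V'\varphi\,d\mu$ for smooth $\varphi$. For $G(w)=\int(x-w)^{-1}d\mu(x)$ and $\re w=t$, this says that
\[
(G(w)+b(t))^2=b(t)^2-\int\frac{V'(x)-V'(t)}{x-w}\,d\mu(x).
\]
So $G$ is bounded and $\mu$ has a bounded density. Letting $\im w\downarrow0$ identifies the density as $\rho=\pi^{-1}\sqrt{q_+}$.

The points $x_i=n\lambda_i$ form a log-gas with $U(x)=\frac{\beta n}2V(x/n)$. Let $I$ be a compact interval containing the support of $\mu$ in its interior. Let $\chi$ be a smooth compactly supported cutoff equal to $1$ near $I$. For $t\in I$ and $z=nt+\zeta$, with $\zeta$ in a compact subset of $\{\im\zeta\ge1\}$ and $n$ large, take
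\[
\varphi(x)=\frac{\chi(x/n)}{x-z}=\frac1{x-z}-\frac1n\,e(x/n),\qquad e(\lambda)=\frac{1-\chi(\lambda)}{\lambda-z/n}.
\]
The function $e$ vanishes on $I$ and has bounded derivative. With $t'=\re z/n$ we obtain
\[
\mathcal L=-\frac\beta2\Big(S^2+V'(t')S+\frac1n\sum_i\frac{(\chi V')(\lambda_i)-V'(t')}{\lambda_i-z/n}\Big)
+O\Big(\frac{|S|}\eta+\frac{\#\{i:\lambda_i\notin I\}}n\Big).
\]
The summands are bounded by the Lipschitz constant of $\chi V'$. Their average converges in probability to the integral in \eqref{bq}, because the empirical measure converges and $\mu$ has no atom at $t$. Thus Lemma \ref{lem:loop} applies with $b(t),q(t)$ and a uniformly bounded $\mathcal E$. For fixed $t$ we have $\|\mathcal E\|_p\to0$, locally uniformly in $\zeta$.

\subsubsection*{The Laguerre ensemble}

Let $x_i=\sqrt{n\lambda_i}$, let $10\le k\le4n$ be real, and put $\tau=k/n$. The points $u_i=x_i^2/(2k)$ form a log-gas on $(0,\infty)$ with $U(u)=\beta\tau u-a'\log u$, where $a'=\frac\beta2(a+1)-1>-1$. For $z=k/2+\zeta$ take $\varphi(u)=1/(u-z)+1/z$, which vanishes at $0$. Then
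\[
\mathcal L=-\frac\beta2S^2-\beta\tau S-\frac{\beta k}z+\frac{a'S}z+O\Big(\frac{|S|}\eta\Big).
\]
So Lemma \ref{lem:loop} applies, for $|\zeta|\le k/4$, with
\begin{equation}\label{bqlag}
b=\tau,\qquad q=4-\tau^2,\qquad\mathcal E=C|\zeta|/k .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
(a) Let $S=S(k+i)$, whose moments are bounded by Lemma \ref{lem:loop}. We have $N\le10\im S$. If $|y-k|\le2$ and $|x_j-k|>3$, then
\[
\Big|\frac1{x_j-y}-\frac1{x_j-k-i}\Big|\le\frac C{1+(x_j-k)^2}.
\]
Hence the sum of $1/(x_j-y)$ over the outside points is $O(|S|)$. Since $U'$ is bounded near $k$, we get $A\le C(1+|S|)$.

(b) By rotation invariance take $k=0$ and $|x_j|<\pi n$. The points $u_j=2n\tan(x_j/2n)$ form a log-gas with $U(u)=(1+\beta(n-1)/2)\log(1+u^2/4n^2)$. The bound on $\|S\|_p$ for a general potential used only a bound on $\chi V'$ and its Lipschitz constant, so it holds for $S=\sum_j1/(u_j-i)$. Again $N\le C|S|$.

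An outside point contributes $\frac\beta{2n}\cot\frac{y-x_j}{2n}$ to $\partial_lg$ at $x_l=y$. For $|y|\le2$ this equals $-\beta/u_j+O(u_j^{-2}+n^{-2})$. Each inside point contributes $O(1)$, through the ratio of chord length to arc length. As in (a), $A\le C(1+|S|)$.

(c) The $x_i$ have density proportional to $\prod_{i<j}|x_i^2-x_j^2|^\beta\prod_ix_i^{2a'+1}e^{-\beta x_i^2/2n}$. The one-body factor contributes $O(1)$ to $\partial_lg$, and so does each factor $(x_l+x_j)^\beta$ with $x_j$ inside. At $x_l=y$ the outside points contribute
\[
\frac{\beta y}k\sum_{j\text{ outside}}\frac1{y^2/(2k)-u_j}.
\]
The increasing map $x\mapsto x^2/(2k)$ is uniformly bi-Lipschitz on $[k-3,k+3]$. The argument of (a) therefore gives $A\le C(1+|S(k/2+i)|)$, where $S$ is the Stieltjes transform of the $u_j$.
\end{proof}

\section{From short intervals to small gaps}

We need one result from Stein's method.

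\begin{proposition}[Barbour and Brown \cite{BaBr}]\label{prop:stein}
Let $\Pi$ be a point process with finite mean on a compact metric space, and let $\mathfrak m$ be a finite measure on that space. The total variation distance between $\Pi$ and the Poisson process of intensity $\mathfrak m$ is at most
\[
\sup_{|h|\le1}\Big|\ee\sum_{z\in\Pi}h(z,\Pi-\delta_z)-\ee\int h(z,\Pi)\,\mathfrak m(dz)\Big|.
\]
\end{proposition}

This is their Stein equation, together with the fact that adding a point changes its solution by at most one.

Let $I$ be a bounded interval, partitioned into intervals $I_1,\dots,I_\ell$, and let $L\ge1$. Assume that the pairs $(X,k)$, for integers $k$ within distance $1$ of $LI$, belong to a tame family. Let $\Pi$ be the point process on $\{2,\dots,M\}\times\{1,\dots,\ell\}\times[0,Y]$ that has an atom $(m,l,y)$ for each atom $(t,y)$ of $\Xi_m(X,L)$ in $I_l\times[0,Y]$.

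Fix a grid $\omega+\eps\zz$ with $\eps\le1/16$, and call the intervals between consecutive grid points \emph{cells}. Define
\[
Z_{m,l}=\frac{d_m+1}{L\eps^{d_m}}\,\#\{\text{cells }B\subset LI_l:N(B)=m\}.
\]

\begin{proposition}\label{prop:poisson}
For any $a_{m,l}\ge0$, the total variation distance between $\Pi$ and the Poisson process with intensity $a_{m,l}\,dy$ is at most
\[
C\big(\eps^{1/4}+\eps^{-1}L^{-1/d_M}\big)+Y\sum_{m,l}\ee|Z_{m,l}-a_{m,l}|.
\]
The constant depends only on $\beta,M,Y,\ell$, an upper bound for $|I|$, and the moment bounds for $A$.
\end{proposition}

\begin{proof}
We use two lemmas, which are proved afterwards. The first bounds the correlation functions.

\begin{lemma}\label{lem:corr}
Let $(X,k)$ belong to a tame family. For $m\ge1$ and measurable $f\ge0$ supported in $[k-1,k+1]^m$,
\[
\ee\Big[A\sum_{i_1,\dots,i_m\text{ distinct}}f(x_{i_1},\dots,x_{i_m})\Big]\le C_m\int f(x)|\Delta(x)|^\beta dx .
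\]
\end{lemma}

In particular, for $s\le\eps$, sets of $m$ points with diameter at most $s$ occur with intensity $O(s^{d_m})$ per unit length. Requiring one more point within distance $h\le1/3$ multiplies this bound by $O(h)$.

On the event $N(B)=m$, let $\nu_B$ be the conditional law of the points in the cell $B$ given those outside it. Let $\nu_B^0$ be the law on $B^m$ with density proportional to $|\Delta|^\beta$. Under $\nu_B^0$ the diameter $r$ has, by homogeneity, the density
\begin{equation}\label{diam}
d_m(d_m+1)\,\eps^{-d_m}r^{d_m-1}(1-r/\eps),\qquad0<r<\eps .
\end{equation}
Let $\mathcal D_s$ be the set of $m$-tuples of diameter at most $s$.

\begin{lemma}\label{lem:cell}
For every cell $B\subset LI$ and every $s\le\eps$,
\[
\ee\big[\ind\{N(B)=m\}\,|\nu_B-\nu_B^0|(\mathcal D_s)\big]\le C\eps^{5/4}s^{d_m}.
\]
\end{lemma}

Put $\delta=\eps^{-1}L^{-1/d_M}$ and $s_m=(Y/L)^{1/d_m}$. We may assume that $\delta$ is small, so that $s_m\le C\delta\eps\le\eps$. Let $\tilde\Pi$ consist of the atoms of $\Pi$ whose cluster is the entire content of a cell contained in some $LI_l$.

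A cluster counted in $\Pi$ but not in $\tilde\Pi$ meets two cells, or lies in a cell containing an endpoint of some $LI_l$, or shares its cell with another point. By Lemma \ref{lem:corr} the expected numbers of these three kinds are $O(\delta)$, $O(\eps/L)$ and $O(\eps)$. Hence $\pp(\tilde\Pi\ne\Pi)\le C(\delta+\eps)$. The same lemma shows that $\tilde\Pi$ has bounded mean and that $\pp(N(B)=m)\le C\eps^{d_m+1}$.

Let $\tilde\Pi_B$ be $\tilde\Pi$ with the contribution of $B$ removed. It is a function of the points outside $B$, as is $N(B)$. For $|h|\le1$, conditioning on those points gives
\[
\ee\sum_{z\in\tilde\Pi}h(z,\tilde\Pi-\delta_z)
=\sum_{m,l}\sum_{B\subset LI_l}\ee\Big[\ind\{N(B)=m\}\int_{\mathcal D_{s_m}}h\big((m,l,Lr^{d_m}),\tilde\Pi_B\big)\,d\nu_B\Big].
\]
We make three replacements on the right.
\begin{enumerate}
\item Replace $\nu_B$ by $\nu_B^0$. There are $O(L/\eps)$ cells, so by Lemma \ref{lem:cell} the error is $O(\eps^{1/4})$.
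\item By \eqref{diam}, the variable $y=Lr^{d_m}$ now has density $(d_m+1)L^{-1}\eps^{-d_m}(1-r/\eps)$. Drop the factor $1-r/\eps$. The error is $O(\delta)$.
\item Replace $\tilde\Pi_B$ by $\tilde\Pi$. They differ only if $B$ contributes an atom, and the expected number of such cells is bounded. The error is $O(L^{-1}\eps^{-d_M})=O(\delta)$.
\end{enumerate}
What remains is $\sum_{m,l}\ee\big[Z_{m,l}\int_0^Yh((m,l,y),\tilde\Pi)\,dy\big]$. The result follows from Proposition \ref{prop:stein} applied to $\tilde\Pi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:corr}]
Condition on the points outside $[k-3,k+3]$, and list those inside in random order. The sum has at most $A^m$ relevant terms, all with the same conditional mean. Condition also on $x_{m+1},\dots,x_N$. The density of $x=(x_1,\dots,x_m)$ is then $\mathcal Z^{-1}|\Delta(x)|^\beta w(x)$, where $\mathcal Z$ is the normalization,
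\[
w(x)=e^{g(x_1,\dots,x_N)}\prod_{l\le m}|Q(x_l)|^\beta,
\]
and $Q$ is a real polynomial of degree at most $A$.

Fix $x\in[k-1,k+1]^m$. On $[x_l-1/A,x_l+1/A]$, Markov's inequality for polynomials gives $\max|Q'|\le A^3\max|Q|$. This interval therefore contains a subinterval $J_l$ of length $h=1/(2A^3)$, next to a maximum point of $|Q|$, on which $|Q|\ge|Q(x_l)|/2$. Together with \eqref{defA}, this shows that $w\ge2^{-m\beta}e^{-m}w(x)$ on $J_1\times\dots\times J_m$.

On at least half the volume of this box, all coordinates are at least $h/(2m^2)$ apart. Hence $\mathcal Z\ge c\,h^{d_m+1}w(x)$, where $d_1=0$. So the conditional density at $x$ is at most $CA^{3(d_m+1)}|\Delta(x)|^\beta$. Taking expectations and using the moment bounds for $A$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
Let $k$ be the integer nearest to the left endpoint of $B$. Call the configuration outside $B$ good if $A\le\eps^{-1/4}$ and it has no point within $\sqrt\eps$ of $B$. In that case each partial derivative of $\log(d\nu_B/d\nu_B^0)$ is at most $A+\beta A/\sqrt\eps\le C\eps^{-3/4}$ in absolute value. Thus $d\nu_B/d\nu_B^0=1+O(\eps^{1/4})$. Since $\pp(N(B)=m)\le C\eps^{d_m+1}$ and $\nu_B^0(\mathcal D_s)\le C(s/\eps)^{d_m}$, good configurations contribute $O(\eps^{5/4}s^{d_m})$.

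For the others, apply Lemma \ref{lem:corr} with $m$ points and $\ind\{A>\eps^{-1/4}\}\le\eps^{1/4}A$, and then with $m+1$ points. This gives
\[
\pp\big(N(B)=m,\ \operatorname{diam}(X\cap B)\le s,\ \text{not good}\big)\le C(\eps^{1/4}+\eps^{1/2})\,\eps s^{d_m},
\]
which bounds the contribution of $\nu_B(\mathcal D_s)$. The same estimate with $s=\eps$, multiplied by $C(s/\eps)^{d_m}$, bounds the contribution of $\nu_B^0(\mathcal D_s)$.
\end{proof}

\section{The Poisson limit on the circle}

\begin{proof}[Proof of Theorem \ref{thm:circ}]
We may assume that $L$, and hence $n$, is large. We apply Proposition \ref{prop:poisson} with $I=I_1=[0,1)$ and $a_{m,1}=c_m$, so we need the mean and variance of $Z_{m,1}$.

By the Dyson and Morris integrals \cite[Chapter 4]{For}, the integral of \eqref{circ} is $(2\pi)^n\gamma_n/\gamma_1^n$, and in the circular ensemble with $n-m$ points
\[
\ee\prod_j|1-e^{i\theta_j}|^{m\beta}=\prod_{j=0}^{n-m-1}\frac{\gamma_j\gamma_{j+2m}}{\gamma_{j+m}^2}
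=\prod_{j=0}^{m-1}\frac{\gamma_j\,\gamma_{n+j}}{\gamma_{m+j}\,\gamma_{n-m+j}}.
\]
The $m$-point correlation function of $X$, divided by $|\Delta(x)|^\beta$, is therefore continuous near the diagonal $x_1=\dots=x_m$, with value there
\[
\kappa_{m,n}=\frac{n!}{(n-m)!\,n^{d_m+1}}\Big(\frac{\gamma_1}{2\pi}\Big)^m\frac{\gamma_{n-m}}{\gamma_n}
\prod_{j=0}^{m-1}\frac{\gamma_j\,\gamma_{n+j}}{\gamma_{m+j}\,\gamma_{n-m+j}}=\kappa_m+O(1/n).
\]
The last equality is Stirling's formula.

Fix $n$ and a cell $B$. As $s\to0$, the expected number of $m$-point subsets of $X\cap B$ with diameter at most $s$ is $\eps s^{d_m}(c_m+O(1/n)+o(1))$. By Lemma \ref{lem:corr} it differs from $\pp(N(B)=m,\operatorname{diam}(X\cap B)\le s)$ by $O(\eps^2s^{d_m})$. Use Lemma \ref{lem:cell} and \eqref{diam}, divide by $\eps s^{d_m}$, and let $s\to0$. This gives
\begin{equation}\label{mean}
(d_m+1)\,\eps^{-d_m-1}\,\pp(N(B)=m)=c_m+O(\eps^{1/4}+1/n).
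\end{equation}
Hence $\ee Z_{m,1}=c_m+O(\eps^{1/4}+1/L)$.

Let $c_0\in(0,1)$ be an exponent for which Proposition \ref{prop:osc} holds. Summing over pairs of cells shows that the number of cells with $m$ points has variance at most $C\eps^{-2}L^{2-c_0}$. The total variation distance in the theorem is thus at most
\[
C\big(\eps^{1/4}+\eps^{-1}L^{-1/d_M}+\eps^{-d_M-1}L^{-c_0/2}\big).
\]
Taking $\eps$ to be a sufficiently small negative power of $L$ proves the claim for the circular ensemble.

For $\Sineb$, fix $L$ and let $n\to\infty$. After increasing $Y$ slightly, so that the limit has no atom at $Y$, the processes in the theorem converge in distribution. Total variation distance is lower semicontinuous under this convergence.
\end{proof}

For later use, let $p_m(\eps)$ be the probability that $\Sineb$ has exactly $m$ points in $[0,\eps)$. It is continuous in $\eps$, and \eqref{mean} gives
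\begin{equation}\label{pm}
(d_m+1)\,p_m(\eps)=\eps^{d_m+1}\big(c_m+O(\eps^{1/4})\big).
\end{equation}

\section{General potentials and the hard edge}

Proposition \ref{prop:poisson} lets us take $L\to\infty$ before $\eps\to0$. For this reason an averaged form of bulk universality, with no rate, is enough. Such statements are known under regularity assumptions on the equilibrium measure \cite{BEY,Shc,LS,EHL}. Since we make no such assumption, we prove the version we need at the end of this section.

Write $\Sineb^\rho$ for $\Sineb$ dilated to have intensity $\rho$, and let $\Sineb^0$ be the empty configuration. A \emph{test functional} is a function $\Phi(X)=\exp(-\sum_{x\in X}f(x))$ with $f\ge0$ in $C_c^1(\rr)$.

\begin{proposition}\label{prop:univ}
Let $P(s)=(s+b)^2+q$ with $b,q$ real, and put $\rho=\pi^{-1}\sqrt{q_+}$. Let $X_n$ be log-gases on intervals that exhaust $\rr$, with $U_n'\to\beta b$ locally uniformly. Suppose that for each $p$ there is a $C_p$ such that, on every compact subset of $\{\im\zeta\ge1\}$,
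\[
\|P(S(\zeta))\|_p\le C_p/\im\zeta\qquad\text{for all large }n.
\]
Then for every test functional $\Phi$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\Big|\frac1R\int_0^R\ee\Phi(X_n-x)\,dx-\ee\Phi(\Sineb^\rho)\Big|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:pot}]
Put $L=n$. Choose a compact interval $I$ as in Section 3 that contains all the $\lambda_i$ with probability tending to one. By Section 3, Proposition \ref{prop:univ} applies to $X-Lt$ for each $t\in I$, with $\rho=\rho(t)$. For a subinterval $J\subset I$, averaging over shifts in $[0,R]$ changes $\int_J\ee\Phi(X-Lt)\,dt$ by $O(R/L)$. Letting $L\to\infty$ and then $R\to\infty$, bounded convergence gives
\begin{equation}\label{avg}
\int_J\ee\Phi(X-Lt)\,dt\to\int_J\ee\Phi(\Sineb^{\rho(t)})\,dt .
\end{equation}
Thus for $t$ uniform on $I$ and independent of $X$, the pair $(t,X-Lt)$ converges in distribution to $(t,\Sineb^{\rho(t)})$.

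Fix a partition $I_1,\dots,I_\ell$ of $I$ and a small $\eps$. For an integer $R$ put
\[
T_R(X)=\frac1R\sum_{j=0}^{R-1}\ind\{N([j\eps,(j+1)\eps))=m\}.
\]
Up to $O(R)$, the number of cells in $LI_l$ with $m$ points is the sum of $T_R(X-x)$ over the grid points $x\in LI_l$. Choose the offset $\omega$ of the grid uniformly in $[0,\eps)$, and include it in the expectation. Then
\[
\ee\Big|\frac{\eps^{d_m+1}}{d_m+1}Z_{m,l}-\int_{I_l}p_m(2\pi\rho(t)\eps)\,dt\Big|
\le\int_{I_l}\ee\big|T_R(X-Lt)-p_m(2\pi\rho(t)\eps)\big|\,dt+o(1).
\]
The functional $T_R$ is bounded and almost surely continuous at $\Sineb^{\rho(t)}$. So as $L\to\infty$ the right side converges to the same integral with $\Sineb^{\rho(t)}$ in place of $X-Lt$. The variable $T_R(\Sineb^{\rho(t)})$ has mean $p_m(2\pi\rho(t)\eps)$, and its variance tends to $0$ as $R\to\infty$ by Proposition \ref{prop:osc}. Hence the left side tends to $0$.

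Let $a_{m,l}=c_m\int_{I_l}(2\pi\rho)^{d_m+1}dt$. By \eqref{pm} we have $\limsup_L\ee|Z_{m,l}-a_{m,l}|\le C\eps^{1/4}$. Average the bound of Proposition \ref{prop:poisson} over $\omega$, and let $L\to\infty$ and then $\eps\to0$. This shows that $\Pi$ converges in total variation to the Poisson process with intensity $a_{m,l}\,dy$. As $M$, $Y$ and the partition are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $X=\{\sqrt{n\lambda_i}\}$. The bidiagonal model \cite{DE} realizes the $\sqrt{\lambda_i}$ as the singular values of a bidiagonal matrix whose entries are $\chi$ variables, with at most $\beta(n+|a|)$ degrees of freedom, divided by $\sqrt\beta$. Hence $X\subset[0,3n]$ with probability tending to one.

We consider two regimes. In the first, $L=n$, $I=[0,3]$ and $\rho(t)=\pi^{-1}\sqrt{(4-t^2)_+}$. In the second, $L\to\infty$ with $L/n\to0$, $I$ is any interval $[0,T]$, and $\rho=2/\pi$.

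Fix $t>0$ in $I$ and put $k=Lt$. By \eqref{bqlag} and Lemma \ref{lem:loop}, Proposition \ref{prop:univ} applies to the points $u_i-k/2$, with $b=\lim k/n$ and $q=4-b^2$. In both regimes $\pi^{-1}\sqrt{q_+}=\rho(t)$. We have
\[
u_i-\frac k2=(x_i-k)\Big(1+\frac{x_i-k}{2k}\Big),
\]
and local counts have bounded mean. So the conclusion of Proposition \ref{prop:univ} also holds for $X-k$, and \eqref{avg} follows.

Since $X$ converges to the simple process $\Bess$, the probability that a cluster starting in $[0,11]$ has diameter at most $(Y/L)^{1/d_m}$ tends to $0$. We may therefore remove $[0,11/L)$ from $I$, after which Proposition \ref{prop:tame}(c) gives tameness. The rest of the proof of Theorem \ref{thm:pot} applies without change and gives the Poisson limit \eqref{intensity} in both regimes.

The first regime is (i). For (ii), note that for fixed $L$ the processes $\Xi_m(X,L)$ converge jointly to $\Xi_m(\Bess,L)$ as $n\to\infty$. Choose $n=n(L)\ge L^2$ so large that the two laws are within $1/L$ in a metric for weak convergence, and use the second regime.

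For (iii), fix $s>0$. If $x_i\ge k$ and $x_{i+1}^2-x_i^2<s$, then $x_{i+1}-x_i<s/(2k)$. By Lemma \ref{lem:corr}, for large $k_0$ the probability that $x_{i+1}^2-x_i^2<s$ for some $x_i\in(k_0,3n]$ is at most
\[
C\sum_{k\ge k_0}(s/k)^{\beta+1}\le Cs^{\beta+1}k_0^{-\beta}.
\]
This bound passes to the limit $n\to\infty$. Thus $\Lambda_{i+1}-\Lambda_i\to\infty$ almost surely, and the minimum is attained. The bound also shows that, up to arbitrarily small probability, every gap smaller than $s$ among the $n\lambda_i$ occurs in a bounded window. Joint convergence of the lowest points now gives (iii).
\end{proof}

It remains to prove Proposition \ref{prop:univ}. As in Bourgade, Erd\H os and Yau \cite{BEY}, we condition on the points outside a long block. We then use strict convexity of the energy in the gaps, which also underlies \cite{EHL}, through the Pr\'ekopa--Leindler inequality in the manner of \cite{BL}.

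\begin{proof}[Proof of Proposition \ref{prop:univ}]
If $q\le0$, then $P$ has real roots and $(\im S)^2\le|P(S)|$. For large $n$ this gives $\ee N([-2R,2R])\le5R\,\ee\im S(iR)\le C\sqrt R$, which proves the claim.

Suppose $q>0$. Since $\im S>0$, the distance from $S$ to the root of $P$ in the lower half plane is at least $\sqrt q$. After a dilation we may therefore assume that $\rho=1$ and, with $s_0=-b+i\pi$,
\begin{equation}\label{local}
\|S(\zeta)-s_0\|_p\le C_p/\im\zeta,\qquad\im\zeta\ge1 .
\end{equation}
The dilation does not affect the range of $\zeta$, because $|S(x+i\eta)-S(x+i\eta')|\le C\im S(x+i\eta')$ for $\eta,\eta'$ in a compact subset of $(0,\infty)$. Let $K$ be a large integer. All estimates below hold for $n$ large depending on $K$. We call an event \emph{likely} if its probability tends to one as $n\to\infty$ and then $K\to\infty$.

\medskip\noindent\textbf{Step 1: Rigidity.}
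Let $2\le r\le2K^2$. Cauchy's theorem on the rectangle with corners $i$, $r+i$, $r+ir$, $ir$, together with \eqref{local}, gives
\[
\Big\|\int_0^r\im S(x+i)\,dx-\pi r\Big\|_p\le C_p\log r .
\]
A point at $y$ contributes $\arctan y+\arctan(r-y)$ to the integral. This differs from $\pi\ind_{[0,r]}(y)$ by at most $C/(1+|y|)+C/(1+|y-r|)$, and by at most $Cr/y^2$ if $|y|\ge2r$. By \eqref{local}, counts in unit intervals are bounded in $L^p$, and so is $\sum_{|x_j|\ge2r}r/x_j^2\le2\im S(ir)$. Hence $\|N([0,r])-r\|_p\le C_p\log r$, and the same holds for $[-r,0]$.

Label the points so that $x_0<0\le x_1$. By Markov's inequality with large $p$ and a union bound over integers $r$, it is likely that
\begin{equation}\label{rigid}
|x_j-j|\le\tfrac13K^{0.1}\qquad\text{for }|j|\le K^2+1 .
\end{equation}
It is also likely that $|S(iK)-s_0|\le K^{-0.9}$ and $\im S(iK^2)\le4$. On these events, comparison with the symmetric lattice gives $\re\sum_{|j|\le K^2}1/(x_j-iK)=O(K^{-0.9})$. Also, for $0\le x\le2K$,
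\[
\sum_{|j|>K^2}\Big|\frac1{x_j-x}-\frac1{x_j-iK}\Big|\le CK\sum_{|j|>K^2}x_j^{-2}\le\frac CK\im S(iK^2).
\]
Since $U_n'\to-\beta\re s_0$, it is therefore likely that
\begin{equation}\label{far}
\Big|U_n'(x)+\beta\sum_{|j|>K^2}\frac1{x_j-x}\Big|\le CK^{-0.9}\qquad\text{for }0\le x\le2K .
\end{equation}

\medskip\noindent\textbf{Step 2: Comparison with a fixed measure.}
Put $v_j=(K+1)x_j/x_{K+1}$ and $v=(v_1,\dots,v_K)$. Under \eqref{rigid} we have $|v_j-j|\le K^{0.1}\max(1,|j|/K)$ for $|j|\le K^2$. Let $\Omega$ be the convex set
\[
\Omega=\big\{K^{-2}\le v_1<\dots<v_K\le K+1-K^{-2},\ \ |v_i-i|\le K^{0.1}\text{ for all }i\big\}.
\]
By \eqref{local} and the proof of Proposition \ref{prop:tame}(a), Lemma \ref{lem:corr} applies on $[0,2K]$ with constants independent of $K$. Its cases $m=1,2$ and \eqref{rigid} show that $v\in\Omega$ is likely.

Let $\mathcal J=\{j:|j|\le K^2\}\setminus\{1,\dots,K\}$. Let $\nu_*$ be the probability measure on $\Omega$ with density proportional to
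\[
|\Delta(v)|^\beta\prod_{i=1}^K\prod_{j\in\mathcal J}|v_i-j|^\beta .
\]
It depends only on $\beta$ and $K$.

Condition on all $x_j$ with $j\notin\{1,\dots,K\}$, and assume that these points satisfy \eqref{rigid} and \eqref{far}. On $\Omega$, the logarithm of the ratio between the conditional density of $v$ and the density of $\nu_*$ is a constant plus
\[
\beta\sum_{i=1}^K\sum_{j\in\mathcal J}\log\frac{|v_i-v_j|}{|v_i-j|}+\sum_{i=1}^KW(v_i),
\]
where $|W'|\le CK^{-0.9}$ by \eqref{far}. We bound its oscillation over $\Omega$. The last sum oscillates by $O(K^{0.2})$. There are $O(K^{0.2})$ pairs with $|i-j|\le8K^{0.1}$, and each of their terms is $O(\log K)$. For any other pair, the derivative of the term in $v_i$ is at most $CK^{0.1}(1+|i-j|/K)/|i-j|^2$, and $v_i$ ranges over an interval of length at most $2K^{0.1}$. The total oscillation is thus $O(K^{0.2}\log K)$, which is at most $K^{1/4}$. Consequently, uniformly over Borel sets $E$,
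\begin{equation}\label{dom}
\pp(v\in E)\le e^{K^{1/4}}\nu_*(E)+o(1)
\end{equation}
as $n\to\infty$ and then $K\to\infty$.

\medskip\noindent\textbf{Step 3: Concentration.}
Let $g_i=v_{i+1}-v_i$ for $1\le i<K$, and for $v,v'\in\Omega$ put
\[
D(v,v')=\sum_{i=1}^{K-1}\Big(\frac{g_i-g_i'}{g_i+g_i'}\Big)^2 .
\]
Write the density of $\nu_*$ as $e^{-H}$. Every logarithmic term of $H$ is convex on $\Omega$, and the nearest neighbor terms give
\[
H\Big(\frac{v+v'}2\Big)\le\frac{H(v)+H(v')}2-\frac\beta2D(v,v').
\]
By the Pr\'ekopa--Leindler inequality, for Borel sets $E,E'\subset\Omega$,
\begin{equation}\label{PL}
\nu_*(E)\,\nu_*(E')\le\exp\Big(-\beta\inf_{E\times E'}D\Big).
\end{equation}

Let $\mathcal I(v)=\int_\rr(1-\Phi(\{v_1,\dots,v_K\}-x))\,dx$, which is a function of the gaps. We have
\[
\frac{\partial\mathcal I}{\partial g_i}=\int\Phi(v-x)\sum_{j=i+1}^Kf'(v_j-x)\,dx .
\]
Suppose $f$ is supported in $[-r_0,r_0]$. The integrand vanishes for $x<v_i-r_0$. For $x>v_i+r_0$ it equals $\partial_x\Phi(v-x)$, so this range contributes at most $1$. In between it is $O(K^{0.1})$ on $\Omega$. Gaps on $\Omega$ are at most $3K^{0.1}$, so Cauchy--Schwarz gives
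\[
|\mathcal I(v)-\mathcal I(v')|\le CK^{0.1}\sum_i|g_i-g_i'|\le CK^{0.7}D(v,v')^{1/2}.
\]
Let $m_K$ be a median of $\mathcal I$ under $\nu_*$. By \eqref{PL}, $\nu_*(|\mathcal I-m_K|\ge K^{0.9})\le4e^{-cK^{0.4}}$. By \eqref{dom}, it is likely that $|\mathcal I(v)-m_K|<K^{0.9}$.

\medskip\noindent\textbf{Step 4: Identification of the limit.}
Under \eqref{rigid}, the integral $\int_0^K(1-\Phi(X_n-x))\,dx$ differs from $\mathcal I(x_1,\dots,x_K)$ by $O(K^{0.1})$. By the derivative bound in Step 3, the latter differs from $\mathcal I(v)$ by $O(K^{0.2})$. Hence
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\Big|\frac1K\int_0^K\ee\Phi(X_n-x)\,dx-\Big(1-\frac{m_K}K\Big)\Big|=0 .
\]
The numbers $m_K$ depend only on $\beta$, $f$ and $K$. By Section 3, this conclusion applies in particular to the Gaussian ensemble at the center of its spectrum, scaled to unit density. That ensemble converges to the stationary process $\Sineb^1$ \cite{VV}. Therefore $1-m_K/K\to\ee\Phi(\Sineb^1)$, which completes the proof.
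\end{proof}

\end{document}
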